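\documentclass[a4paper,twoside,leqno]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{miniremark}[theorem]{}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\G}{\mathbf{G}(n,k)}
\newcommand{\B}{\mathbf{B}}
\newcommand{\h}{\mathbf{h}_F}
\newcommand{\HM}{\mathscr{H}}
\newcommand{\cnt}[1]{\mathscr{C}^{#1}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\QEC}{\mathrm{QEC}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
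\DeclareMathOperator{\Tan}{Tan}

\title{Second Order Rectifiability of Anisotropic Varifolds\\ in Arbitrary Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The atomic condition characterises the integrands for which varifolds with positive density and locally bounded anisotropic first variation are rectifiable. We develop the higher order theory in every dimension $k\ge2$, every codimension, and every multiplicity. Suppose the integrand is of class~$\cnt3$ and satisfies the quadratic exposed condition. First we prove that a rectifiable varifold with density at least one and locally bounded first variation is rectifiable of class~$2$, and we compute its mean curvature from the covering submanifolds. This extends the theorems of Brakke, Sch\"atzle, and Menne. Next, for smooth integrands and stationary varifolds, we obtain rectifiability of class~$\infty$. Finally, in every codimension at least two, we construct stationary rectifiable varifolds which are not rectifiable of class~$2$, for integrands arbitrarily close to area. Hence the lower density bound, which is unnecessary at first order, cannot be omitted at second order.
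\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a positive function on the Grassmannian $\G$ of unoriented $k$-planes in~$\R^n$, and let $V$ be a $k$-varifold in an open set $U\subseteq\R^n$. The first variation of $\int F(S)\ud V(x,S)$ is
\[
\delta_FV(g)=\int F(S)\tr(P_S\circ\D g(x))\ud V(x,S).
\]
Here $P_S$ is a projection of $\R^n$ onto $S$, in general oblique, which is determined by the first derivatives of~$F$; it is denoted $P_F(S)$ in~\cite{JKL}. If the total variation $\|\delta_FV\|$ is a Radon measure, we write $-\h(V,\cdot)\|V\|$ for the absolutely continuous part of $\delta_FV$ with respect to the weight~$\|V\|$. We say that $V$ is \emph{rectifiable of class~$l$} if it is rectifiable and countably many $k$-dimensional submanifolds of class~$\cnt l$ cover $\|V\|$~almost all of~$U$.

For the area integrand, Allard~\cite{All72} proved that positive density and locally bounded first variation imply rectifiability. For integral varifolds, Brakke~\cite[5.8]{Bra} showed that the mean curvature is perpendicular. Following work of Sch\"atzle~\cite{Sch04,Sch09}, Menne~\cite{Men} proved that such varifolds are rectifiable of class~$2$ and that their mean curvature is that of the covering submanifolds. Santilli~\cite{San} obtained rectifiability of class~$2$ for real densities bounded below, assuming bounded mean curvature. Stationary integral varifolds are rectifiable of class~$\infty$ by Brena, De~Lellis, and Franceschini~\cite{BDF}, and their regularity almost everywhere is announced in~\cite{OAI}. This theory relies on the monotonicity formula, which is not available for other integrands.

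In the anisotropic setting the first order question was settled by De~Philippis, De~Rosa, and Ghiraldin~\cite{DDG}: Allard's rectifiability theorem holds for $F$ exactly when $F$ satisfies the \emph{atomic condition}. Jakimiuk, Kolasi\'nski, and Le\'sniak~\cite{JKL} introduced a quantitative version, the \emph{quadratic exposed condition}~$\QEC$ (see~\ref{mr:QEC}), and showed that it is equivalent to a Caccioppoli inequality. It holds for uniformly convex norms in codimension one~\cite[3.2]{KS26}, in a $\cnt2$~neighbourhood of area~\cite{DT}, and for the examples of~\cite{DFT}. The Michael--Simon inequality was proved for a large class of integrands by Firester and Tsiamis~\cite{FT}, and for all atomic integrands by De~Philippis, Gennaioli, Pigati, and Rindler~\cite{DGPR}. De~Rosa, Firester, and Tsiamis~\cite{DFT} established Allard's regularity theorem under~$\QEC$. That theorem concerns points of density one and mean curvature in $L^q$ with $q>k$.

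The closest second order results are due to Kolasi\'nski and Santilli. They treat codimension one and bounded mean curvature. In~\cite{KS25} they prove rectifiability of class~$2$ for supports of locally finite measure. In~\cite{KS26} they prove perpendicularity and locality on the layer of density one, and leave higher densities open. In codimension at least two the equation is a system without a maximum principle, and we know of no earlier second order result at points of higher multiplicity.

\subsection*{Main results}
\addcontentsline{toc}{subsection}{Main results}

Throughout, $2\le k<n$, and $\Theta=\Theta^k(\|V\|,\cdot)$ is the density of~$V$. For a submanifold $M$ of class~$\cnt2$ we write $\h(M,\cdot)$ for the mean $F$-curvature of the associated varifold of multiplicity one. It is normal to~$M$.

\begin{theorem}[see~\ref{mr:proofA}]\label{thm:A}
Suppose $F\in\QEC$ is of class~$\cnt3$, $V$ is a rectifiable $k$-varifold in~$U$, $\Theta\ge1$ at $\|V\|$~almost all points, and $\|\delta_FV\|$ is a Radon measure. Then $V$ is rectifiable of class~$2$.

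Moreover, let $M$ be a $k$-dimensional submanifold of class~$\cnt2$. For $\|V\|$~almost all $a\in M$, the function $\Theta|M$ is approximately differentiable at~$a$ and
\begin{equation}\label{eq:formula}
\h(V,a)=\h(M,a)+F(T)\,P_T^*\bigl(\operatorname{ap\,grad}\log(\Theta|M)(a)\bigr),
\qquad\text{where }T=\Tan(M,a).
\end{equation}
\end{theorem}

The first variation may have a singular part, and no upper bound on mass ratios is assumed. An integer valued function has zero approximate gradient almost everywhere, so we obtain the following.

\begin{corollary}\label{cor:B}
If in addition $V$ is integral, then $\h(V,a)=\h(M,a)$ for $\|V\|$~almost all $a\in M$. In particular $\h(V,\cdot)$ is almost everywhere perpendicular to~$V$. Two such varifolds have the same mean $F$-curvature $\HM^k$~almost everywhere on the set where both have positive density.
\end{corollary}

\begin{theorem}[see~\ref{mr:proofC}]\label{thm:C}
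Suppose $F\in\QEC$ is of class~$\cnt\infty$, $V$ is rectifiable, $\Theta\ge1$ at $\|V\|$~almost all points, and $\delta_FV=0$. Then $V$ is rectifiable of class~$\infty$.
\end{theorem}

The theorem of~\cite{DDG} requires only that the density be positive. Its literal second order analogue is false.

\begin{theorem}[see~\ref{mr:proofD}]\label{thm:D}
Suppose $n-k\ge2$. Every $\cnt\infty$~neighbourhood of the area integrand contains an $F\in\QEC$ with the following property. There exist a rectifiable $k$-varifold $V$ in~$\R^n$ with $\delta_FV=0$ and a $k$-dimensional Lipschitzian graph~$\Sigma$ such that $\Theta\ge1$ at $\HM^k$~almost all points of~$\Sigma$, and $\HM^k(\Sigma\cap M)=0$ for every $k$-dimensional submanifold $M$ of class~$\cnt2$.
\end{theorem}

\subsection*{Organisation of the paper}
\addcontentsline{toc}{subsection}{Organisation of the paper}

Section~\ref{sec:basic} fixes notation and states the results quoted from~\cite{JKL} and~\cite{DGPR}. Section~\ref{sec:lin} constructs vectorfields which linearise the first variation.

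Section~\ref{sec:decay} shows that the squared tilt decays almost everywhere like $r^{1+1/(k+1)}$. The blow-up scheme goes back to Allard and Brakke~\cite[5.7]{Bra}. Their Lipschitzian approximations are replaced by a compactness lemma and the isoperimetric inequality.

Section~\ref{sec:second} proves~\ref{thm:A}. As in~\cite{Men}, the point is that the average of the sheets almost solves an elliptic system. Menne compares this average with solutions of nonlinear Dirichlet problems. We instead cut the varifold down to a sawtooth region, project it, and estimate Littlewood--Paley pieces. The use of Marcinkiewicz integrals and singular integrals follows Calder\'on and Zygmund~\cite{CZ}.

Section~\ref{sec:smooth} proves~\ref{thm:C}. The idea of measuring the excess relative to stationary graphs is taken from~\cite{BDF}. Section~\ref{sec:example} contains the construction for~\ref{thm:D}, which is independent of the other proofs. The questions left open are in~\ref{q}.

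\section{Basic notions and notation}\label{sec:basic}

\begin{miniremark}
This section collects the properties of~$\QEC$ and the consequences of the isoperimetric inequality which we need. In sections~\ref{sec:basic}--\ref{sec:smooth}, $F\in\QEC$ is of class at least~$\cnt3$. The letters $c$ and $C$ denote positive constants which may change from line to line.
\end{miniremark}

\begin{miniremark}
We set $p=n-k$ and $Q_T=1-P_T$. The map $T\mapsto P_T$ is of class~$\cnt2$. The distance $|S-T|$ between planes is that between the orthogonal projections onto them. We write $\B(a,r)$ for open balls and $\B=\B(0,1)$.

Given a rectifiable varifold $V$, we let $S=S(x)$ be its tangent plane and $\nabla^S$ the tangential gradient. We put
\[
\sigma=F(S)\|V\|,\qquad\lambda=\|\delta_FV\|.
\]
We call $V$ \emph{admissible} if $\lambda$ is a Radon measure and $\Theta\ge1$ at $\|V\|$~almost all points. When $\lambda$ is Radon, there is a unit vectorfield $\eta$ with
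\[
\int\tr(P_S\,\D g)\ud\sigma=\delta_FV(g)=\int\eta\bullet g\ud\lambda .
\]
\end{miniremark}

\begin{miniremark}\label{mr:QEC}
The condition $F\in\QEC$ means that there are uniformly bounded $N_T\in\Hom(\R^n,\R^n)$, for $T\in\G$, such that
\begin{equation}\label{eq:QEC}
N_T|T=0\quad\text{and}\quad\tr(P_SN_T)\ge c|S-T|^2\qquad\text{for }S,T\in\G.
\end{equation}
These are the adjoints of the normals in~\cite[6.2]{JKL}. By~\cite[6.4 and 6.8]{JKL} we may assume that $T\mapsto N_T$ is of class~$\cnt1$ and that $P_TN_T=0$. By~\cite[6.9 and section~4]{JKL}, $F$ satisfies the atomic condition, so the next theorem applies.
\end{miniremark}

\begin{theorem}[{see~\cite[Theorem~1.6]{DGPR}}]\label{thm:MS}
If $F$ satisfies the atomic condition, there is $C<\infty$ such that $\sigma(\R^n)^{1-1/k}\le C\lambda(\R^n)$ for every admissible varifold in $\R^n$ of finite mass.
\end{theorem}

\begin{lemma}\label{lem:sob}
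There are $\varepsilon_0>0$ and $C<\infty$ such that the following hold for admissible $V$ in~$U$.
\begin{enumerate}
\item[(a)] If $f\ge0$ is Lipschitzian, has compact support in~$U$, and is of class~$\cnt1$ on $\{f>0\}$, then
\[
\int f^2\ud\sigma\le C\,\sigma\{f>0\}^{2/k}\int|\nabla^Sf|^2\ud\sigma+C(\sup f)^2\,\lambda(\spt f)^{k/(k-1)}.
\]
\item[(b)] If $\B(x,2s)\subseteq U$ and $\sigma(\B(x,2s))\le\varepsilon_0s^k$, then $\sigma(\B(x,s))\le C\lambda(\B(x,2s))^{k/(k-1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $m(t)=\sigma\{f>t\}$, $d(t)=\int_{\{f>t\}}|\nabla^Sf|\ud\sigma$, and $\Lambda=\lambda\{f>0\}$. Test $\delta_FV$ with $\beta(f)g$, where $\beta$ approximates the characteristic function of $(t,\infty)$. This shows that for almost all $t>0$ the restriction of $V$ to $\{f>t\}$ has total first variation at most $\Lambda-Cd'(t)$. By~\ref{thm:MS}, for almost all $t>0$,
\begin{equation}\label{eq:alt}
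\text{either}\quad m(t)\le C\Lambda^{k/(k-1)}\quad\text{or}\quad m(t)^{1-1/k}\le-Cd'(t).
\end{equation}
Multiplying by $2t$ and integrating gives
\[
\int f^2\ud\sigma\le C(\sup f)^2\Lambda^{k/(k-1)}+C\,m(0)^{1/k}\int f|\nabla^Sf|\ud\sigma ,
\]
and (a) follows from Young's inequality.

For (b), the same argument gives~\eqref{eq:alt} for $f=(2s-|\cdot-x|)_+$, and now $-d'\le-m'$. If the first alternative fails at $t=s$, it fails on $(0,s)$. Then $(m^{1/k})'\le-c$ almost everywhere on $(0,s)$, so $m(0)\ge(cs)^k$. This is excluded if $\varepsilon_0<c^k$.
\end{proof}

The next lemma is a variant of Allard's strong constancy lemma~\cite{All86}.

\begin{lemma}\label{lem:cpt}
Suppose $\Omega\subseteq\R^k$ is an open ball, $f_j$ is bounded in $L^\infty(\Omega)$, $\varepsilon_j\to0$, and
\[
\Bigl|\int f_j\dv\xi\ud z\Bigr|\le C\sup|\xi|+\varepsilon_j\sup|\D\xi|
\qquad\text{for }\xi\in\cnt1_c(\Omega,\R^k).
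\]
Then a subsequence of $f_j$ converges almost everywhere.
\end{lemma}

\begin{proof}
A weak$^*$ limit satisfies the same inequality with $\varepsilon_j=0$. Subtracting it, we may assume $f_j\to0$ weakly$^*$. By mollification the inequality extends to Lipschitzian $\xi$ with compact support.

Fix $\zeta\in\cnt\infty_c(\Omega)$ and set $\xi_j=\zeta\,\nabla\Delta^{-1}(\zeta f_j)$. Then $\xi_j$ is bounded in $W^{1,2}$, and both $\xi_j$ and $\dv\xi_j-\zeta^2f_j$ tend to zero uniformly. Let $\Lambda>1$. Lipschitzian truncation~\cite[6.6.3]{EG} gives $\xi_j'$ with $|\D\xi_j'|\le C\Lambda$ which agrees with $\xi_j$ outside a set of measure $C\Lambda^{-2}$. Composing with the retraction onto a ball and multiplying by a fixed cut-off function, we may assume that $\sup|\xi_j'|\le\sup|\xi_j|$ and that $\xi_j'$ has compact support in~$\Omega$. Since $\int|\D\xi_j-\D\xi_j'|\le C/\Lambda$, testing with $\xi_j'$ yields $\limsup_j\int\zeta^2f_j^2\le C/\Lambda$. Let $\Lambda\to\infty$.
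\end{proof}

\section{Linearisation of the first variation}\label{sec:lin}

\begin{miniremark}
We attach an elliptic operator $L_T$ to each plane~$T$. We then construct vectorfields $g$ for which $\tr(P_S\D g)$ does not depend on~$S$ up to quadratic errors. This allows us to linearise without representing the varifold as a graph.
\end{miniremark}

\begin{miniremark}\label{mr:coord}
Write $x=(z,y)\in\R^k\times\R^p$ and $\pi(x)=z$, and regard both factors as subspaces of~$\R^n$. Let $T$ be the graph of a linear map $A_T:\R^k\to\R^p$ with norm at most one. Set
\[
\iota_Tz=(z,A_Tz),\qquad\kappa_T(z,y)=y-A_Tz,\qquad J_T=\pi P_T|\R^p .
\]
Then $x=\iota_T\pi x+\kappa_Tx$, hence $\pi P_T=\pi+J_T\kappa_T$. For $S\in\G$ put
\[
X=\kappa_TP_S\iota_T\in\Hom(\R^k,\R^p),\qquad Y=\pi P_SQ_T|\R^p\in\Hom(\R^p,\R^k).
\]
Both vanish for $S=T$. For $S$ near~$T$ we have $\kappa_TP_S=(A_S-A_T)\pi P_S$, so $X=A_S-A_T+O(|S-T|^2)$. By Taylor's formula there is a unique bilinear form $b_T$ on $\Hom(\R^k,\R^p)$, of class~$\cnt1$ in~$T$, such that
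\begin{equation}\label{eq:b}
\tr(YZ)=b_T(X,Z)+O(|S-T|^2|Z|)\qquad\text{for all }S\in\G\text{ and all }Z.
\end{equation}
Define $\psi_T(Z)\in\Hom(\R^p,\R^k)$, and the operator $L_T$ acting on maps $\varphi:\R^k\to\R^p$, by
\[
\tr(\psi_T(Z)Z')=-b_T(Z',Z)\ \text{ for all }Z',\qquad
L_T\varphi\bullet h=\dv\bigl(\psi_T(\D\varphi)h\bigr)\ \text{ for }h\in\R^p .
\]
Thus $\int w\bullet L_T\varphi=\int b_T(\D w,\D\varphi)$ for smooth $w$ and compactly supported smooth~$\varphi$.
\end{miniremark}

\begin{lemma}\label{lem:ell}
The symbol of $L_T$ is invertible at each $\omega\in\R^k\smallsetminus\{0\}$.
\end{lemma}

\begin{proof}
Since $N_T|T=0$ and $P_TN_T=0$, we have $N_T=Q_TR\kappa_T$ with $R=\kappa_TN_T|\R^p$. For $S$ near $T$ and $Z=A_S-A_T$,
\[
\tr(P_SN_T)=\tr(\kappa_TP_SQ_TR)=\tr(ZYR)=b_T(Z,RZ)+O(|Z|^3).
\]
So \eqref{eq:QEC} gives $b_T(Z,RZ)\ge c|Z|^2$ for all~$Z$. The symbol is the bilinear form $(h,v)\mapsto b_T(h\otimes\omega,v\otimes\omega)$ on~$\R^p$. It is non-degenerate, as one sees by taking $v=Rh$.
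\end{proof}

\begin{lemma}\label{lem:test}
Suppose $\ell$ is affine, $\D\ell=A_T$, $h(x)=y-\ell(z)$, the maps $\xi:\R^k\to\R^k$ and $\varphi:\R^k\to\R^p$ are smooth, and
\[
g(x)=\iota_T\xi(z)+Q_T\varphi(z)+\iota_T\bigl(\D\xi(z)J_T+\psi_T(\D\varphi(z))\bigr)h(x).
\]
Then for every $S\in\G$
\[
\tr(P_S\D g)=\dv\xi+(J_T^*\nabla\dv\xi+L_T\varphi)\bullet h+O\bigl((|S-T|^2+|h|^2)\,\Xi(z)\bigr),
\]
where $\Xi=|\D\xi|+|\D^2\xi|+|\D\varphi|+|\D^2\varphi|$.
\end{lemma}

\begin{proof}
Put $I=\pi P_S\iota_T$ and $m=\D\xi J_T+\psi_T(\D\varphi)$. Since $\D h=\kappa_T$,
\[
\tr(P_S\D g)=\tr\bigl((I+J_TX)\D\xi\bigr)+\bigl(\tr(Y\D\varphi)+\tr(\psi_T(\D\varphi)X)\bigr)+\tr\bigl(I\,\D_z(mh)\bigr),
\]
where $h$ is held fixed in the last term. The identity $P_TP_SP_T=P_T-P_T(P_S-P_T)^2P_T$ gives $I+J_TX=\pi P_TP_S\iota_T=1+O(|S-T|^2)$. The middle term is $O(|S-T|^2|\D\varphi|)$ by~\eqref{eq:b}. In the last term use $I=1+O(|S-T|)$.
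\end{proof}

\begin{lemma}\label{lem:graph}
Suppose $v$ is of class~$\cnt2$, its graph is $F$-stationary, and $T(z)$ is the tangent plane at $(z,v(z))$. If $G(z)\in\R^n$ is of class~$\cnt1$ and $P_{T(z)}G(z)=0$ for all~$z$, then
\[
|\tr(P_S\,\D G(z)\,\pi)|\le C|S-T(z)|\,|\D G(z)|\qquad\text{for }S\in\G.
\]
\end{lemma}

\begin{proof}
Test the first variation of the graph with $f(z)G(z)$ for a scalar test function~$f$. The term containing $\D f$ vanishes because $P_TG=0$. Hence $\tr(P_{T(z)}\D G(z)\pi)=0$ for all~$z$.
\end{proof}

\section{Decay of height and tilt}\label{sec:decay}

\begin{miniremark}
The aim of this section is~\ref{thm:decay}. We measure height relative to stationary graphs. Planes suffice for~\ref{thm:A}, and the general case is needed in section~\ref{sec:smooth}. We fix
\[
\gamma=1/(k+1).
\]
\end{miniremark}

\begin{lemma}\label{lem:cacc}
There is $\varepsilon_1>0$ with the following property. Suppose $V$ is admissible in~$\B$, $v$ is defined on the unit disc of~$\R^k$, $\|v\|_{\cnt2}\le1/10$, and the graph of $v$ is $F$-stationary. Let $h=y-v(z)$ and $E=\int_\B|h|^2\ud\sigma\le\varepsilon_1$. Then
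\[
\int_{\B(0,3/4)}|S-T(z)|^2\ud\sigma\le C\bigl(E+E^{1/(k+2)}\lambda(\B)+\lambda(\B)^{k/(k-1)}\bigr).
\]
\end{lemma}

\begin{proof}
If $E=0$, then $S=T(z)$ almost everywhere. Otherwise set $t=\Gamma E^{1/(k+2)}$, with $\Gamma$ large and then $\varepsilon_1$ so small that $t\le1/10$. If $x\in\B(0,9/10)$ and $|h(x)|\ge t$, then $|h|\ge t/2$ on $\B(x,t/4)$. Therefore
\[
\sigma(\B(x,t/4))\le4E/t^2\le\varepsilon_0(t/8)^k .
\]
Apply~\ref{lem:sob}(b) to a covering by such balls with bounded overlap. As $k/(k-1)>1$, we get
\begin{equation}\label{eq:tail}
\sigma\bigl(\B(0,9/10)\cap\{|h|\ge t\}\bigr)\le C\lambda(\B)^{k/(k-1)}.
\end{equation}
Take cut-off functions with $\zeta(z)=1$ for $|z|\le3/4$, $\zeta(z)=0$ for $|z|\ge4/5$, $\chi(y)=1$ for $|y|\le1$, and $\chi(y)=0$ for $|y|\ge2$. Set
\[
g=\zeta(z)^2\chi(h/t)\,N_{T(z)}h .
\]
Then $\spt g\subseteq\B(0,9/10)$, $|g|\le Ct$, and $|\D g|\le C$. At a point $x$ with $|h(x)|<t$ we have $\D g=\zeta^2N_{T(z)}+\D G\,\pi$, where $G=\zeta^2N_{T(\cdot)}h_0$ and $h_0=h(x)$ is held fixed. Here we used $N_T\kappa_T=N_T$. By~\eqref{eq:QEC} and~\ref{lem:graph},
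\[
\tr(P_S\D g)\ge c\zeta^2|S-T(z)|^2-C\zeta|S-T(z)||h|\ge\tfrac c2\zeta^2|S-T(z)|^2-C|h|^2 .
\]
Integrate, use $|\delta_FV(g)|\le Ct\lambda(\B)$, and estimate the set $\{|h|\ge t\}$ by~\eqref{eq:tail}.
\end{proof}

\begin{miniremark}\label{mr:generic}
Let $V$ be admissible. By rectifiability and differentiation of measures, $\|V\|$~almost every point is \emph{generic} in the following sense. After a translation and a rotation, the point is the origin, and there are $\theta>0$ and a graph $M=\{y=u(z)\}$ of class~$\cnt1$, with $u(0)=0$ and $\D u(0)=0$, such that
\begin{equation}\label{eq:generic}
|\sigma-\theta\HM^k\res M|(\B(0,r))=o(r^k),\qquad\lambda(\B(0,r))=O(r^k).
\end{equation}
We fix such a point. A subscript $r$ indicates the image under the dilation by~$1/r$. Thus $\lambda_r(\B)=O(r)$, and $\sigma_r-\theta\HM^k\res M_r$ tends to zero in total variation on~$\B$. Moreover $\int_\B|S-\R^k|\ud\sigma_r\to0$, because $S=\Tan(M,\cdot)$ almost everywhere on~$M$. We write $b$ and $L$ for $b_T$ and $L_T$ with $T=\R^k$, and $\Omega=\R^k\cap\{|z|<1/2\}$.
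\end{miniremark}

\begin{proposition}\label{prop:blow}
Suppose $r_j\to0$, $\sigma_j=\sigma_{r_j}$, and $\lambda_j=\lambda_{r_j}$. Suppose the functions $v_j$ have $F$-stationary graphs over the unit disc, $\|v_j\|_{\cnt2}\to0$, and
\[
h_j=y-v_j(z),\qquad E_j=\int_\B|h_j|^2\ud\sigma_j>0,\qquad\lambda_j(\B)^{1+\gamma}\le E_j .
\]
Then there is a smooth $w:\Omega\to\R^p$ with $\theta\int_\Omega|w|^2\le1$ and $\int b(\D w,\D\varphi)=0$ for $\varphi\in\cnt\infty_c(\Omega,\R^p)$, such that along a subsequence
\[
\int_{\B(0,1/4)}\bigl|h_j-E_j^{1/2}w(z)\bigr|^2\ud\sigma_j=o(E_j).
\]
\end{proposition}

\begin{proof}
We have $E_j\to0$ and $\lambda_j(\B)\le E_j^{(k+1)/(k+2)}$. Hence $\lambda_j(\B)=o(E_j^{1/2})$ and $\lambda_j(\B)^{k/(k-1)}=o(E_j)$. Set $w_j=E_j^{-1/2}h_j$, and let $T_j(z)$ be the tangent planes of the graph of~$v_j$. Since $\D h_j$ vanishes on~$T_j(z)$, \ref{lem:cacc} gives
\begin{equation}\label{eq:energy}
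\int_{\B(0,3/4)}\bigl(E_j^{-1}|S-T_j(z)|^2+|\nabla^Sw_j|^2\bigr)\ud\sigma_j\le C .
\end{equation}
Fix a cut-off function $\chi(y)$, equal to one near the origin and supported in $\{|y|<1/4\}$.

\emph{Convergence in measure.} Let $f_j$ be the arctangent of a component of~$w_j$, and put $\tilde f_j(z)=f_j(z,u_{r_j}(z))$. Test the first variation with $f_j\chi(y)\xi(z)$, where $\xi\in\cnt1_c(\Omega,\R^k)$. By~\eqref{eq:energy}, the terms not containing $\D\xi$ are at most $C\sup|\xi|$. By~\ref{mr:generic}, the remaining term is $\theta\int\tilde f_j\dv\xi\ud z+o(1)\sup|\D\xi|$. Thus~\ref{lem:cpt} applies, and along a subsequence $w_j(z,u_{r_j}(z))$ converges almost everywhere in~$\Omega$ to some $w$ with possibly infinite components. Integrating $\min\{|w_j|^2,\Lambda\}$ and letting $j\to\infty$ and then $\Lambda\to\infty$ shows $\theta\int_\Omega|w|^2\le1$. By~\ref{mr:generic} again,
\begin{equation}\label{eq:meas}
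\sigma_j\bigl(\B\cap\{z\in\Omega,\ |w_j-w(z)|>\varepsilon\}\bigr)\to0\qquad\text{for }\varepsilon>0 .
\end{equation}

\emph{The equation.} For $\varphi\in\cnt\infty_c(\Omega,\R^p)$ test with
\[
g=\chi(y)\bigl(Q_{T_j(z)}\varphi(z)+\iota_{T_j(z)}\psi_{T_j(z)}(\D\varphi(z))h_j\bigr).
\]
The set $\{\chi\ne1\}$ has $\sigma_j$~measure $O(E_j)$ in~$\B$. Elsewhere $\D g$ is the derivative computed in~\ref{lem:test} for the plane $T=T_j(z)$, plus the terms which come from differentiating~$T_j$. By~\ref{lem:graph}, applied to $G=Q_{T_j(\cdot)}\varphi_0$ with $\varphi_0$ fixed, these terms contribute $O(|\D^2v_j|(|S-T_j(z)|+|h_j|))$ to $\tr(P_S\D g)$. Using~\eqref{eq:energy} and $|\delta_FV_{r_j}(g)|\le C\lambda_j(\B)$, we obtain
\[
\int_\B\chi\,L_{T_j(z)}\varphi\bullet h_j\ud\sigma_j=o(E_j^{1/2}).
\]
Now~\eqref{eq:meas} and the bound $\int_\B|w_j|^2\ud\sigma_j=1$ give $\int w\bullet L\varphi=0$. By~\ref{lem:ell}, $w$ is smooth.

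\emph{Absence of concentration.} Apply~\ref{lem:sob}(a) to $f=\zeta\,(|w_j|-\Lambda)_+$, where $0\le\zeta\in\cnt\infty_c(\B(0,1/2))$ equals one on $\B(0,1/4)$. We have $\sigma_j\{f>0\}\le\Lambda^{-2}$ and $\sup f\le CE_j^{-1/2}$. Therefore, by~\eqref{eq:energy},
\[
\limsup_{j\to\infty}\int_{\B(0,1/4)}(|w_j|-\Lambda)_+^2\ud\sigma_j\le C\Lambda^{-4/k}.
\]
Since $w$ is bounded on $\{|z|\le1/4\}$, this and~\eqref{eq:meas} finish the proof.
\end{proof}

\begin{theorem}\label{thm:decay}
At a generic point, in the coordinates of~\ref{mr:generic},
\[
\int_{\B(0,r)}\bigl(|S-\R^k|^2+r^{-2}|y|^2\bigr)\ud\sigma=O(r^{k+1+\gamma}).
\]
\end{theorem}

\begin{proof}
Let $H(r)$ be the minimum of $r^{-k-2}\int_{\B(0,r)}|y-\ell(z)|^2\ud\sigma$ over affine~$\ell$, and let $\ell_r$ attain it. By~\eqref{eq:generic}, for small $r$ and all affine~$\ell$,
\begin{equation}\label{eq:affine}
\sup_{|z|\le r}|\ell(z)|^2\le Cr^{-k}\int_{\B(0,r)}|\ell(z)|^2\ud\sigma .
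\end{equation}
In particular $|\ell_r(0)|/r+|\D\ell_r|\to0$.

Let $w$ be as in~\ref{prop:blow} and let $\ell_w$ be its affine Taylor polynomial at the origin. Interior estimates give $\theta\int_{|z|<\tau}|w-\ell_w|^2\le C_0\tau^{k+4}$ for $\tau\le1/4$, with $C_0$ independent of~$w$. Fix $\tau$ with $C_0\tau^2<\tau^{3/2}$. We claim that for all small~$r$
\[
H(\tau r)\le\tau^{3/2}H(r)\quad\text{or}\quad H(r)<\lambda_r(\B)^{1+\gamma}.
\]
Otherwise both fail along some $r_j\to0$. Then~\ref{prop:blow} applies to the rescalings $v_j$ of~$\ell_{r_j}$, and the competitor $v_j+E_j^{1/2}\ell_w$ gives $H(\tau r_j)\le(C_0\tau^2+o(1))H(r_j)$. This is a contradiction.

It follows that $H(\tau r)\le\tau^{3/2}H(r)+Cr^{1+\gamma}$. As $1+\gamma<3/2$, iteration gives $H(r)=O(r^{1+\gamma})$. By~\eqref{eq:affine}, $\sup_{|z|\le r}|\ell_r-\ell_{r/2}|\le Cr^{(3+\gamma)/2}$. Summing over dyadic scales yields $\sup_{|z|\le r}|\ell_r|\le Cr^{(3+\gamma)/2}$, which proves the height estimate. The tilt estimate follows from~\ref{lem:cacc} with $v=0$, because $(1+\gamma)/(k+2)=\gamma$ and $k/(k-1)>1+\gamma$.
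\end{proof}

\section{Second order rectifiability}\label{sec:second}

\begin{miniremark}
Here we prove~\ref{thm:A}. The individual sheets of $V$ may be far from twice differentiable, but their total height satisfies a linear system with errors controlled by~\ref{thm:decay}. On a compact set where $V$ has only one sheet, the second order behaviour of the total height passes to that sheet.
\end{miniremark}

\begin{miniremark}\label{mr:K}
By~\ref{thm:decay}, $\|V\|$~almost all of $U$ is covered by countably many compact sets $K$ of the following kind. After a rotation, $K$ lies in the graph of a function $u:\R^k\to\R^p$ of class~$\cnt1$ with $\operatorname{Lip}u\le1/4$, and $\Theta\ge1$ on~$K$. For $a\in K$ put $z_a=\pi(a)$. Let $\ell_a$ be the affine Taylor polynomial of $u$ at~$z_a$, let $T_a$ be the graph of $\D u(z_a)$, and let $h_a(x)=y-\ell_a(z)$. Then for some $r_0>0$ and $C<\infty$,
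\begin{equation}\label{eq:K}
\sigma(\B(a,r))\le Cr^k,\qquad
\int_{\B(a,r)}\bigl(|S-T_a|^2+r^{-2}|h_a|^2\bigr)\ud\sigma\le Cr^{k+1+\gamma}
\end{equation}
whenever $a\in K$ and $0<r\le r_0$. We fix one such~$K$. Constants may now depend on $V$ and~$K$, and we abbreviate the subscript $T_a$ to~$a$.
\end{miniremark}

\begin{lemma}\label{lem:cut}
There is a Borel function $0\le\chi\le1$, equal to one on~$K$, such that $W=\chi V$ has compact support and finite first variation, $\delta_FW\res K=\delta_FV\res K$, and
\[
|y-u(z)|\le2\dist(z,\pi K)\qquad\text{on }\spt\|W\| .
\]
\end{lemma}

\begin{proof}
Put $d=\dist(z,\pi K)$, $\varrho=|y-u(z)|$, and $Z=\{x:\varrho\ge d,\ 0<\varrho<r_0/5\}$. For $0<s<r_0/5$, choose an $s/4$-net of $K$ with at most $Cs^{-k}$ points. If $x\in Z$ and $s\le\varrho<2s$, some point $a$ of the net satisfies $|z-z_a|\le\varrho+s/4$. Then $|x-a|<5s$ and $|h_a(x)|\ge\varrho-|z-z_a|/2\ge s/4$. By~\eqref{eq:K},
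\[
\sigma(Z\cap\{s\le\varrho<2s\})\le Cs^{1+\gamma},\qquad\text{hence}\qquad\int_Z\varrho^{-1}\ud\sigma<\infty .
\]
Let $\zeta\in\cnt\infty_c(U)$ satisfy $0\le\zeta\le1$, equal one near~$K$, and be supported in $\{\varrho<r_0/5\}$. Let $\beta:[0,\infty)\to[0,1]$ be Lipschitzian, equal to one on $[0,1]$ and to zero on $[2,\infty)$. For $t>0$ set $\chi_t=\zeta\,\beta(\varrho/(d+t))$. The second factor is locally constant outside $\{d+t\le\varrho\le2(d+t)\}$, and on this set its local Lipschitz constant is at most $C/\varrho$. The product rule, applied to mollifications of~$\chi_t$, gives
\[
|\delta_F(\chi_tV)-\chi_t\,\delta_FV|\le C(\varrho^{-1}\mathbf1_Z+|\D\zeta|)\,\sigma .
\]
The right side is a finite measure which does not depend on $t$ and vanishes on~$K$. Let $\chi$ be the pointwise limit of $\chi_t$ as $t\downarrow0$.
\end{proof}

\begin{miniremark}\label{mr:W}
From now on $\sigma$, $\lambda$, and $\eta$ refer to~$W$, and the lower density bound off $K$ is no longer needed. The estimates~\eqref{eq:K} hold for all $r>0$, and
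\begin{equation}\label{eq:cone}
|x-a|\le C|z-z_a|\qquad\text{for }x\in\spt\sigma,\ a\in K .
\end{equation}
Define measures on $\R^k$ by
\[
\nu=\pi_\#\sigma,\qquad m_a=\pi_\#(h_a\sigma),\qquad\mu=\pi_\#(\eta\lambda).
\]
Over $\pi K$, the varifold $W$ is carried by~$K$. So for almost all $a\in K$ the density of $\nu$ at $z_a$ is
\[
\vartheta(a)=F(T_a)\,\Theta(a)\,\det\bigl(1+\D u(z_a)^*\D u(z_a)\bigr)^{1/2}\in[c,C].
\]
By Egorov's theorem, after replacing $K$ by compact subsets which exhaust it in measure, we may assume that uniformly for $a\in K$
\begin{equation}\label{eq:egorov}
\lambda(\B(a,r))\le Cr^k\ \text{ for }r>0,\qquad
r^{-k}|\nu-\vartheta(a)\mathscr L^k|(\B(z_a,r))\to0\ \text{ as }r\to0 .
\end{equation}
Only \eqref{eq:K}, \eqref{eq:cone}, and \eqref{eq:egorov} are used in \ref{lem:eq}--\ref{lem:CZ}.

For a measure $m$ and a Schwartz function $f$ on~$\R^k$ write
\[
\langle m,f\rangle_{a,r}=r^{-k}\int f((z-z_a)/r)\ud m(z).
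\]
The symbol $\|f\|$ denotes a Schwartz seminorm of sufficiently high order, depending only on~$k$.
\end{miniremark}

\begin{lemma}\label{lem:eq}
For $a\in K$, $0<r\le1$, and Schwartz maps $\xi:\R^k\to\R^k$ and $\varphi:\R^k\to\R^p$,
\[
r^{-1}\langle\nu,\dv\xi\rangle_{a,r}+r^{-2}\langle m_a,J_a^*\nabla\dv\xi+L_a\varphi\rangle_{a,r}
=\langle\mu,\iota_a\xi+Q_a\varphi\rangle_{a,r}+O\bigl((\|\xi\|+\|\varphi\|)\,\mathcal E(a,r)\bigr),
\]
where
\[
\mathcal E(a,r)=r^\gamma+r^{-k-1}\int(1+|z-z_a|/r)^{-k-2}|h_a|\ud\lambda\le C .
\]
\end{lemma}

\begin{proof}
Test $\delta_FW$ with $g((x-a)/r)$, where $g$ is the field of~\ref{lem:test} for $T_a$, and divide by~$r^k$. The part of $g$ which is linear in the height contributes the integral against $\lambda$ in~$\mathcal E$. The error in~\ref{lem:test} contributes at most
\[
Cr^{-k-1}\int(1+|z-z_a|/r)^{-k-5}\bigl(|S-T_a|^2+r^{-2}|h_a|^2\bigr)\ud\sigma .
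\]
Splitting into dyadic annuli and using \eqref{eq:K} and~\eqref{eq:cone}, we see that this is at most $Cr^\gamma$. Likewise $\mathcal E\le C$ follows from \eqref{eq:egorov} and $|h_a|\le2|x-a|$.
\end{proof}

\begin{miniremark}\label{mr:LP}
Let $\rho$ be a real even Schwartz function on~$\R^k$ with $\hat\rho(\omega)=1$ for $|\omega|\le1$ and $\hat\rho(\omega)=0$ for $|\omega|\ge2$. Put
\[
\rho_r=r^{-k}\rho(\cdot/r),\qquad m_a^r=m_a*\rho_r,\qquad\nu^r=\nu*\rho_r .
\]
For the rest of this section $r$ ranges over the numbers $2^{-j}$, $j\ge0$.

Let $\mathscr S_0$ consist of the Schwartz functions with Fourier transform supported in $\{1/2\le|\omega|\le2\}$. It contains $\rho_1-\rho_2$. By~\ref{lem:ell}, every pair $(f_0,f_1)$ in $\mathscr S_0$ can be written as
\begin{equation}\label{eq:solve}
(f_0,f_1)=(\dv\xi,\ J_a^*\nabla\dv\xi+L_a\varphi)\qquad\text{with }\xi,\varphi\text{ in }\mathscr S_0,
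\end{equation}
with bounds on seminorms which are uniform in~$a$. So \ref{lem:eq} and~\eqref{eq:egorov} give $|\langle m_a,f\rangle_{a,r}|\le C\|f\|r^2$ and $|\langle\nu,f\rangle_{a,r}|\le C\|f\|r$ for $f\in\mathscr S_0$. Apply this to translates of derivatives of $\rho_1-\rho_2$. For some $N=N(k)$ and all $l\le3$ we obtain
\begin{equation}\label{eq:piece}
|\D^l(m_a^r-m_a^{2r})(z)|+r|\D^l(\nu^r-\nu^{2r})(z)|\le Cr^{2-l}(1+|z-z_a|/r)^N .
\end{equation}
As $r\to0$, both $m_a^r(z_a)$ and $\D m_a^r(z_a)$ tend to zero by~\eqref{eq:K}, and $\nu^r(z_a)\to\vartheta(a)$ by~\eqref{eq:egorov}. Summing \eqref{eq:piece} over the scales smaller than~$r$ therefore gives
\begin{equation}\label{eq:centre}
|m_a^r(z_a)|+r|\D m_a^r(z_a)|+r|\nu^r(z_a)-\vartheta(a)|\le Cr^2 .
\end{equation}
Summing over the scales between $r$ and $1$ gives $|\D^3m_a^r(z)|+|\D^2\nu^r(z)|\le Cr^{-1}(1+|z-z_a|/r)^N$ and
\begin{equation}\label{eq:q}
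q(a,r):=1+|\D^2m_a^r(z_a)|+|\D\nu^r(z_a)|\le C(1+\log(1/r)).
\end{equation}
Taylor's formula at $z_a$ now yields
\begin{equation}\label{eq:taylor}
|m_a^r(z)|+r|\D m_a^r(z)|+r|\nu^r(z)-\vartheta(a)|+r^2|\D\nu^r(z)|
\le Cr^2q(a,r)(1+|z-z_a|/r)^{N+3}.
\end{equation}
\end{miniremark}

\begin{lemma}\label{lem:two}
For $a,a'\in K$ put $\Delta=\ell_{a'}-\ell_a$ and $[\Delta]_r=|\Delta(z_{a'})|+r|\D\Delta|$. Then, uniformly in $a$ and~$a'$ as $r\to0$,
\begin{equation}\label{eq:two}
|m_a^r(z_{a'})-\vartheta(a')\Delta(z_{a'})|+r|\D m_a^r(z_{a'})-\vartheta(a')\D\Delta|\le Cr^2+o(1)[\Delta]_r .
\end{equation}
If $r$ is small and $r/2<|a-a'|\le r$, then
\begin{equation}\label{eq:whitney}
|u(z_{a'})-\ell_a(z_{a'})|+r|\D u(z_{a'})-\D u(z_a)|+r|\vartheta(a')-\vartheta(a)|\le Cr^2q(a,r).
\end{equation}
\end{lemma}

\begin{proof}
We have $m_a=m_{a'}+\Delta\,\nu$ and $\Delta*\rho_r=\Delta$. The contribution of $m_{a'}$ to~\eqref{eq:two} is estimated by~\eqref{eq:centre} at~$a'$. By~\eqref{eq:egorov} and~\eqref{eq:K}, replacing $\nu$ by $\vartheta(a')\mathscr L^k$ costs $o(1)[\Delta]_r$. This proves~\eqref{eq:two}.

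Now use~\eqref{eq:taylor} at $z=z_{a'}$ and absorb the term $o(1)[\Delta]_r$. This gives $[\Delta]_r\le Cr^2q(a,r)$, which bounds the first two terms in~\eqref{eq:whitney}. For the third, compare both $\vartheta(a)$ and $\vartheta(a')$ with $\nu^r(z_{a'})$ by \eqref{eq:taylor} and~\eqref{eq:centre}.
\end{proof}

\begin{lemma}\label{lem:CZ}
For $\HM^k$~almost all $a\in K$ we have $\sum_r\mathcal E(a,r)<\infty$ and $\sup_rq(a,r)<\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:q} and~\eqref{eq:whitney}, $|h_a(a')|\le C|a-a'|^{3/2}$ for $a,a'\in K$. Choosing $a'\in K$ nearest to~$x$, we get $|h_a(x)|\le C(\dist(x,K)+|x-a|^{3/2})$. Summing over $r$ and using~\eqref{eq:cone},
\[
\sum_r\mathcal E(a,r)\le C+C\int\frac{\dist(x,K)+|x-a|^{3/2}}{|x-a|^{k+1}}\ud\lambda(x).
\]
The integral of the quotient over $a\in K$ is bounded independently of $x\in\spt\sigma$, because $K$ lies in a Lipschitzian graph and $|x-a|\ge\dist(x,K)$. Fubini's theorem gives the first assertion.

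By~\ref{lem:eq} and~\eqref{eq:solve}, each component of $\D^2(m_a^r-m_a^{2r})(z_a)$ and of $\D(\nu^r-\nu^{2r})(z_a)$ equals $\langle\mu,f\rangle_{a,r}+O(\mathcal E(a,r))$. Here $f$ has components in $\mathscr S_0$ and depends on $a$ but not on~$r$. So it suffices to show that for almost all $a\in K$
\begin{equation}\label{eq:max}
\mathcal M_f(a):=\sup_{i\ge0}\Bigl|\sum_{j=0}^i\langle\mu,f\rangle_{a,2^{-j}}\Bigr|<\infty\qquad\text{for every scalar }f\in\mathscr S_0 .
\end{equation}
Fix a Schwartz function $f^0$ whose Fourier transform equals one on $\{1/2\le|\omega|\le2\}$ and is supported in $\{1/4\le|\omega|\le3\}$. Put $f^l=f^0(\cdot-l)$ for $l\in\mathbf Z^k$. Expanding $\hat f$ in a Fourier series on $[-\pi,\pi]^k$ gives $f=\sum_lf(l)f^l$ for $f\in\mathscr S_0$.

The kernel $\sum_{j\ge0}2^{jk}f^l(2^j\cdot)$ is a Calder\'on--Zygmund kernel with bounded Fourier transform, and its constants grow polynomially in~$|l|$. Its partial sums differ from its sharp truncations by terms dominated by the Hardy--Littlewood maximal operator. The weak type estimate for maximal singular integrals~\cite[Chapter~I, section~7]{Ste93}, extended to finite measures by mollification, gives an $N_1$ with
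\[
\HM^k\bigl(K\cap\{\mathcal M_{f^l}>t\}\bigr)\le C(1+|l|)^{N_1}/t\qquad\text{for }t>0 .
\]
By the Borel--Cantelli lemma, $\sup_l(1+|l|)^{-N_1-k-1}\mathcal M_{f^l}(a)<\infty$ for almost all~$a$. Since $f(l)$ decays rapidly, \eqref{eq:max} follows.
\end{proof}

\begin{miniremark}\label{mr:proofA}
\emph{Proof of~\ref{thm:A}.} By~\ref{lem:CZ}, almost all of $K$ is covered by countably many compact sets $K'$ on which $q$ is bounded. By~\eqref{eq:whitney} and Whitney's theorem~\cite[Chapter~VI, Theorem~4]{Ste70}, $u|\pi K'$ has an extension of class~$\cnt{1,1}$, and $\Theta|K'$ is Lipschitzian. By~\cite[3.1.15 and 3.1.16]{Fed} we may subdivide further, up to a null set, so that the following holds. The set $K'$ lies in the graph $\tilde M$ of a Lipschitzian function of class~$\cnt2$, with tangent planes $T_a$ at $a\in K'$. Moreover, $\Theta=\tilde\theta$ on~$K'$ for some $0\le\tilde\theta\in\cnt1_c(\tilde M)$. This proves rectifiability of class~$2$ and the approximate differentiability of~$\Theta$.

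Let $\tilde W$ be the varifold carried by $\tilde M$ with multiplicity~$\tilde\theta$. By the product rule, $\h(\tilde W,\cdot)$ is given on $K'$ by the right side of~\eqref{eq:formula}. Two submanifolds of class~$\cnt2$ have the same second order jet at almost all common points. So it remains to prove that $\h(V,\cdot)=\h(\tilde W,\cdot)$ almost everywhere on~$K'$.

The varifold $\tilde W$ satisfies \eqref{eq:K}, \eqref{eq:cone}, and \eqref{eq:egorov} on~$K'$, with the same $\ell_a$ and~$\vartheta(a)$. Mark its measures by tildes. Let $a\in K'$ be such that $z_a$ is a point of density of $\pi K'$ and a Lebesgue point of the measure $\mu-\tilde\mu$, and such that \ref{lem:CZ} holds at $a$ for both varifolds. Set
\[
f_r(z)=r^{-2}(m_a^r-\tilde m_a^r)(z_a+rz),\qquad g_r(z)=r^{-1}(\nu^r-\tilde\nu^r)(z_a+rz).
\]
By~\eqref{eq:taylor}, these functions and their gradients have a common polynomial bound. Given $z\in\R^k$, choose $a'=a'(r)\in K'$ with $(z_{a'}-z_a)/r\to z$. Then $[\Delta]_r=O(r^2)$. Applying \eqref{eq:two} and~\eqref{eq:centre} at $a'$ to both varifolds, we get
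\[
\limsup_{r\to0}\bigl(|f_r(z)|+|g_r(z)|\bigr)\le C,\qquad\text{with $C$ independent of }z .
\]
Let $f$ be a Schwartz function with Fourier transform supported in the unit ball. Let $s$ and $\varepsilon$ be negative powers of two, and let $r=\varepsilon s$. Then
\begin{align*}
s^{-2}\langle m_a-\tilde m_a,f\rangle_{a,s}&=\varepsilon^2\int f(z)f_r(z/\varepsilon)\ud z,\\
s^{-1}\langle\nu-\tilde\nu,f\rangle_{a,s}&=\varepsilon\int f(z)g_r(z/\varepsilon)\ud z .
\end{align*}
By Fatou's lemma, the upper limits of their moduli as $s\to0$ are at most $C\varepsilon\int|f|$. The left sides do not depend on~$\varepsilon$, so they tend to zero.

Apply~\ref{lem:eq} to $W$ and $\tilde W$, with $\hat\xi$ and $\hat\varphi$ supported in the unit ball, and subtract. The error terms tend to zero by~\ref{lem:CZ}. Hence the density of $\mu-\tilde\mu$ at $z_a$ is orthogonal to $\iota_a\int\xi+Q_a\int\varphi$. This vector is arbitrary in~$\R^n$, so the density vanishes. Over $\pi K'$ the measures $\mu$ and $\tilde\mu$ are the projections of $\delta_FV\res K'$ and $\delta_F\tilde W\res K'$. Their absolutely continuous parts therefore agree. Since $\|V\|\res K'=\|\tilde W\|\res K'$, the proof is complete.\qed
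\end{miniremark}

\section{Stationary varifolds}\label{sec:smooth}

\begin{miniremark}
In this section $F$ is of class~$\cnt\infty$, $V$ is admissible, and $\lambda=0$. We work at a generic point, as in~\ref{mr:generic}. Correcting the reference graph by the entire blow-up, instead of its affine part, gives decay of every order.
\end{miniremark}

\begin{lemma}\label{lem:improve}
There is $C<\infty$ such that for each $\varepsilon>0$ there is $\delta>0$ with the following property. Suppose $r\le\delta$, $v$ has an $F$-stationary graph over the unit disc, $\|\D v\|_{\cnt{1,1/2}}\le\delta$, and $E=\int_\B|y-v(z)|^2\ud\sigma_r\le\delta$. Then there is $v'$ with an $F$-stationary graph over the disc of radius $1/4$ such that
\[
\|v'-v\|_{\cnt{2,1/2}}\le CE^{1/2},\qquad\int_{\B(0,1/4)}|y-v'(z)|^2\ud\sigma_r\le\varepsilon E .
\]
\end{lemma}

\begin{proof}
The mean $F$-curvature of a graph of class~$\cnt2$ is normal, and $\ker P_{\R^k}$ is transversal to planes near~$\R^k$. So a graph with small slope is stationary if and only if its first variation vanishes on the fields $Q_{\R^k}\varphi(z)$. This is a smooth quasilinear system $\mathcal F(v)=0$ in divergence form. By~\eqref{eq:b}, its linearisation at $0$ is $F(\R^k)$ times the transpose of~$L$. By~\ref{lem:ell}, this operator has a bounded right inverse $\cnt{0,1/2}\to\cnt{2,1/2}$ on the closed disc of radius~$1/4$: extend the right side and convolve with a fundamental solution.

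Choose $C$ greater than one plus the $\cnt{2,1/2}$ norm on that disc of every $w$ as in~\ref{prop:blow}. Suppose the conclusion fails for some $\varepsilon$ and for data $r_j,v_j,E_j$ with $\delta=1/j$. Then $E_j>0$, since otherwise $v'=v_j$ would do. Also $v_j\to0$ in $\cnt{2,1/2}$, by~\eqref{eq:generic} and $E_j\to0$. Let $w$ be given by~\ref{prop:blow}. As $\D\mathcal F(0)w=0$, we have $\mathcal F(v_j+E_j^{1/2}w)=o(E_j^{1/2})$ in $\cnt{0,1/2}$. The contraction principle gives solutions $v_j'$ with $\|v_j'-v_j-E_j^{1/2}w\|_{\cnt{2,1/2}}=o(E_j^{1/2})$. By~\ref{prop:blow} they satisfy the conclusion for large~$j$, a contradiction.
\end{proof}

\begin{miniremark}\label{mr:proofC}
\emph{Proof of~\ref{thm:C}.} Fix an integer $N\ge2$ and take $\varepsilon=4^{-k-2-2N}$. Start with $v=0$ at a small scale $r_0$, and apply~\ref{lem:improve} at the scales $r_i=4^{-i}r_0$, rescaling after each step. The excesses satisfy $E_i\le4^{-2Ni}E_0$. Rescaling does not increase $\|\D v\|_{\cnt{1,1/2}}$, so this norm stays below $C\sum_iE_i^{1/2}\le\delta$ if $r_0$ is small. Thus the iteration continues indefinitely. In the original coordinates it yields stationary graphs $v_i$ over the discs of radius $r_i$ with
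\[
\int_{\B(0,r_i)}|y-v_i(z)|^2\ud\sigma\le Cr_i^{k+2+2N},\qquad\sup|v_{i+1}-v_i|\le Cr_i^{N+1}.
\]
Apply Schauder estimates first to the quasilinear system, and then to the linear system satisfied by $v_{i+1}-v_i$. They give $|\D^l(v_{i+1}-v_i)|\le Cr_i^{N+1-l}$ for $l\le N$ on the disc of radius $r_{i+1}/2$. Summing in~$i$, we find that $|\D^Nv_i|\le C$ on the disc of radius $r_i/2$. Moreover, the Taylor polynomials of $v_i$ of degree $N-1$ at the origin converge to a polynomial $Q$ with $|v_i-Q|\le Cr_i^N$ on that disc. Consequently
\[
\int_{\B(0,r)}|y-Q(z)|^2\ud\sigma=O(r^{k+2N}).
\]

Now let $K$ and $u$ be as in~\ref{mr:K}. Near a generic point of~$K$, the graph of $Q$ is also a smooth graph in the coordinates used for~$u$. By Chebyshev's inequality, $u|\pi K$ is therefore approximately differentiable of every order almost everywhere. Let $\alpha>0$. By~\cite[Theorem~1]{LT}, for each $l$ there is $u_l$ of class~$\cnt l$ which agrees with $u$ on $\pi K$ outside a set of measure $2^{-l}\alpha$. At points of density of the set where all these functions agree, so do their derivatives of each common order. On compact sets of such points, Whitney's theorem for jets of infinite order~\cite{Whi} gives an extension of class~$\cnt\infty$. Let $\alpha\to0$.\qed
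\end{miniremark}

\section{Failure of second order rectifiability without a lower density bound}\label{sec:example}

\begin{miniremark}
We prove~\ref{thm:D} by constructing a stationary network for a norm on $\R^3$ and multiplying it by~$\R^{k-1}$. For a non-Euclidean norm, a segment can transmit a force in a direction which is not parallel to that force; compare the characterisation of ellipsoids by planar shadow boundaries due to Blaschke and Kakutani. We use this to split a force repeatedly while keeping all its parts aimed at a given line. The total size of the parts then tends to infinity, and they bend the line at a negligible cost.
\end{miniremark}

\begin{miniremark}\label{mr:norm}
Write points of $\R^3$ as $(s,f)\in\R\times\R^2$, and let $\alpha$ be the polar angle of~$f$. Choose $\beta\in\cnt\infty_c((0,\infty))$ equal to one on $[1,5]$. For small $\varepsilon>0$,
\[
\Phi^\circ(s,f)=(s^2+|f|^2)^{1/2}+\varepsilon|f|\,\beta(|s|/|f|)\cos(2\alpha+|s|/|f|)
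\]
is a smooth uniformly convex norm. Let $\Phi$ be its dual norm. Both norms are Euclidean near $\pm e_1$.

For a unit vector $e$ and $0\ne f\in e^\perp$, let $\mathcal D_e(f)$ be the interior in $e^\perp$ of the convex cone generated by the $e^\perp$~components of the vectors $\nabla\Phi^\circ(se+f)$, $s\in\R$. Let $e=e_1$, $|f|=1$, and $1\le s\le5$. The component of $\nabla\Phi^\circ(s,f)$ along $f$ is positive, and the angular component $-2\varepsilon\sin(2\alpha+s)$ takes both signs as $s$ varies. Hence $f\in\mathcal D_{e_1}(f)$. By compactness there are an open neighbourhood $\mathcal U$ of $e_1$ in the sphere and $0<\delta<\pi/2$ such that
\begin{equation}\label{eq:aim}
f\in\mathcal D_e(f')\quad\text{whenever $e\in\mathcal U$ and $f,f'\in e^\perp\smallsetminus\{0\}$ form an angle at most $\delta$}.
\end{equation}
We take $\mathcal U$ within angle $1/10$ of $e_1$, and so small that $\Phi$ is Euclidean near $\pm\mathcal U$.

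A \emph{network} is a finite sum of segments with positive multiplicities. We write $\partial$ for the first variation with respect to~$\Phi$, regarded as a vector measure. For a segment $[x,x']$ of multiplicity $w$ it equals
\[
\phi\,(\boldsymbol\delta_{x'}-\boldsymbol\delta_x),\qquad\text{where }\phi=w\nabla\Phi(x'-x).
\]
A given $\phi\ne0$ occurs for some $w$ whenever $x'-x$ is a positive multiple of $\nabla\Phi^\circ(\phi)$. Dilations do not change~$\phi$.
\end{miniremark}

\begin{lemma}\label{lem:amp}
Let $e\in\mathcal U$. For arbitrarily large $A$ there are an integer $m$, vectors $f_1,\dots,f_m\in e^\perp$ with $|f_i|=A/m$ and $|\sum_if_i|=1$, and a network $G$ such that, with $b_i=(2i-1)/(2m)$,
\[
\partial G=-\tfrac12\sum_if_i(\boldsymbol\delta_{b_ie}+\boldsymbol\delta_{-b_ie})+e\,\kappa+R,\qquad\|R\|\le2 .
\]
Here $\kappa$ is a signed measure of total mass zero, supported in the points $\pm e$ and $\pm b_ie$.
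\end{lemma}

\begin{proof}
Say that $f\in e^\perp$ is \emph{aimed} at $x$ if the $e^\perp$~component $x^\perp$ of $x$ is a positive multiple of~$f$. Suppose this holds. Write $f=f_++f_-$, where $f_\pm\in e^\perp$ form angles $\pm\delta$ with $f$ and have length $|f|/(2\cos\delta)$.

By~\eqref{eq:aim}, $x^\perp-tf_\pm\in\mathcal D_e(f_\pm)$ for small $t>0$. So this vector is a finite positive combination of the generators of the cone. Hence there is a polygonal path from a point $x_\pm$ with $x_\pm^\perp=tf_\pm$ to~$x$, each of whose segments carries a vector $\phi=se+f_\pm$ for some~$s$. Its first variation is $f_\pm(\boldsymbol\delta_x-\boldsymbol\delta_{x_\pm})$ plus atoms parallel to~$e$. Note that $f_\pm$ is aimed at~$x_\pm$.

Start with a unit vector $f_0\in e^\perp$ at $x_0=f_0$ and repeat this step for $l$ generations. With $m=2^l$ and $A=(\cos\delta)^{-l}$ we obtain a network $G_0$ such that
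\[
\partial G_0=f_0\boldsymbol\delta_{x_0}-\sum_{i=1}^mf_i\boldsymbol\delta_{x_i}+e\sum_jc_j\boldsymbol\delta_{y_j},\qquad
|f_i|=A/m,\quad\sum_if_i=f_0,\quad x_i^\perp=t_if_i,\quad t_i>0 .
\]
The total mass of $\partial G_0$ is zero, so $\sum_jc_j=0$.

Dilate $G_0$ by a small factor~$\tau$. Join $\tau y_j$ to $(\operatorname{sign}c_j)e$ by a segment of multiplicity~$|c_j|$. Up to $O(\tau)$, this moves the atom $c_je$ to $\pm e$. Next join $\tau x_i$ to each of the points $\pm b_ie$ by a segment of multiplicity $w_i=b_i/(2\tau t_i)$. The unit directions of these two segments are $\pm e-\tau t_if_i/b_i+O(\tau^2)$, so they carry the vectors $\pm w_ie-f_i/2+O(\tau)$. Up to $O(\tau)$ they cancel the atom $-f_i$ at $\tau x_i$ and create the atoms $\pm w_ie-f_i/2$ at $\pm b_ie$. Let $R$ consist of the atom $f_0$ and all the errors, and take $\tau$ small.
\end{proof}

\begin{lemma}\label{lem:bend}
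Let $e$, $A$, $m$, and $b_i$ be as in~\ref{lem:amp}, and let $\Gamma_0$ be the segment $[-e,e]$ with multiplicity $w\in[1/2,2]$. For small $t>0$ there are a weighted polygonal path $\Gamma$ from $-e$ to $e$ and a network $G'$ of mass $O(t)$ such that
\[
\|\partial\Gamma+\partial G'-\partial\Gamma_0\|\le4t .
\]
The path has interior vertices $\pm b_ie+O(t)$, directions $e+O(t)$, and multiplicities $w+O(t)$. It turns by an angle at least $tA/(5m)$ at each interior vertex.
\end{lemma}

\begin{proof}
Identify $\R e$ with~$\R$. Let $v:[-1,1]\to e^\perp$ be the even piecewise affine function with $v(\pm1)=0$ and $v''=-\frac12\sum_if_i(\boldsymbol\delta_{b_i}+\boldsymbol\delta_{-b_i})$. Then $|v'(\pm1)|=1/2$. Let $\omega$ be the step function which vanishes outside $[-1,1]$ and has derivative~$\kappa$.

Let $\Gamma$ be the path $s\mapsto se+tv(s)/w$ with multiplicity $w+t\omega(s)$. Its segments carry the vectors $we+t(\omega e+v')+O(t^2)$. Obtain $G'$ from $G$ by multiplying the multiplicities by $t$ and moving the endpoints $\pm b_ie$ to the corresponding vertices of~$\Gamma$. This move changes the carried vectors by $O(t^2)$. At the interior vertices the terms of order $t$ cancel. What remains is $tR$, two atoms of size $t/2$ at $\pm e$, and errors of total size $O(t^2)$. The turning angles are $tA/(2mw)+O(t^2)$.
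\end{proof}

\begin{miniremark}\label{mr:proofD}
\emph{Proof of~\ref{thm:D}.} We construct weighted polygonal graphs $\Gamma_j$ of functions $u_j:[0,1]\to\R^2$, starting from $\Gamma_0=[0,e_1]$ with multiplicity one. Given $\Gamma_{j-1}$, choose for each of its segments the data of~\ref{lem:amp} with $A\ge10\,j\,2^j$. Divide the segment into equal pieces of small length $2\ell$. Replace each piece according to~\ref{lem:bend}, dilated by~$\ell$, with $t=2^{-j}\ell$. This defines $\Gamma_j$ and a network $G_j$, the sum of the added networks. Since $\Gamma_{j-1}$ has length at most~$2$,
\begin{equation}\label{eq:cost}
\|\partial\Gamma_j+\partial G_j-\partial\Gamma_{j-1}\|\le C2^{-j}.
\end{equation}
By taking the numbers $\ell$ small we make the mass of $G_j$, and the changes of $u_j$, of its slope, and of the multiplicity, as small as we wish. In particular we arrange that the masses are summable, the directions stay in~$\mathcal U$, the multiplicities stay in $[1/2,2]$, and slopes and multiplicities converge uniformly. Let $\Gamma$ be the limit, a weighted graph of a Lipschitzian function~$u$.

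The points $\pm b_i$ are the centres of $2m$ equal cells of $[-1,1]$. Hence at stage $j$ the interval $[0,1]$ is partitioned into cells $I$, with $|I|\le2\ell/m$ and $|I|\le1/j$, with the following property. Inside $I$ the function $u_j$ has exactly one corner, it lies in the middle third of~$I$, and the slope jumps there by at least $2^{-j}\ell A/(5m)\ge j|I|$. We require the later stages to be so small that $\sup|u-u_j|\le\eta_j:=\min_I|I|^2/20$.

Let $v:[0,1]\to\R^2$ be of class~$\cnt2$, and suppose $\{u=v\}$ fills more than $9/10$ of a cell $I$ of stage~$j$. Then on each side of the corner it contains two points at distance at least $|I|/5$. Comparing the two difference quotients of $v$ with the two slopes of $u_j$ gives
\[
j|I|\le|I|\sup|v''|+20\eta_j/|I|,\qquad\text{so}\qquad j\le\sup|v''|+1 .
\]
Thus for large $j$ the set $\{u=v\}$ fills at most $9/10$ of each cell. By Lebesgue's density theorem it has measure zero.

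The rectifiable varifold $\Gamma+\sum_jG_j$ has finite mass. By~\eqref{eq:cost}, its first variation is an atomic measure $\sum_i\phi_i\boldsymbol\delta_{x_i}$ with $\sum_i|\phi_i|<\infty$. For each $i$ add the ray from $x_i$ in the direction $\nabla\Phi^\circ(\phi_i)$ with multiplicity $\Phi^\circ(\phi_i)$; its first variation is $-\phi_i\boldsymbol\delta_{x_i}$. The result is a $\Phi$-stationary rectifiable varifold $V_1$ in~$\R^3$ with locally finite mass.

Finally write $\R^n=\R^{k-1}\times\R^3\times\R^{n-k-2}$ and let $\xi_0$ be a unit $(k-1)$-vector orienting the first factor. For a $k$-vector $\xi$ define $\tau\in\R^3$ by $\tau\bullet v=\xi\bullet(\xi_0\wedge v)$ for $v\in\R^3$. Choose a smooth $\chi$ which vanishes on $[0,1/3]$ and equals one on $[2/3,1]$, and set
\[
\Psi(\xi)=|\xi|+\chi(|\tau|/|\xi|)\bigl(\Phi(\tau)-|\tau|\bigr).
\]
Let $F(S)=\Psi(\xi)$, where $\xi$ is a unit $k$-vector orienting~$S$. Then $F\to1$ in $\cnt\infty$ as $\varepsilon\to0$. So $F\in\QEC$ for small~$\varepsilon$, by~\cite[Proposition~3.10]{DT} and~\cite[6.3]{JKL}.

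For a unit $\tau\in\R^3$ we have $\nabla\Psi(\xi_0\wedge\tau)=\xi_0\wedge\nabla\Phi(\tau)$. Hence, for $S=\R^{k-1}\times\R\tau$,
\[
F(S)\tr(P_S\D g)=\Phi(\tau)\sum_{i=1}^{k-1}\partial_ig_i+\nabla\Phi(\tau)\bullet\partial_\tau g .
\]
The first term integrates to zero along $\R^{k-1}$, and the second integrates to zero along~$V_1$. Thus $V=2\,(\R^{k-1}\times V_1)$ is $F$-stationary. Its density is at least one almost everywhere on $\Sigma=\R^{k-1}\times\operatorname{graph}u$. If a submanifold of class~$\cnt2$ met $\Sigma$ in a set of positive measure, it would be a graph over $\R^{k-1}\times\R e_1$ near a point of density of that set. By Fubini's theorem, $u$ would then agree with a function of class~$\cnt2$ on a set of positive measure, which we have excluded.\qed
\end{miniremark}

\begin{question}\label{q}
Does~\ref{thm:A} remain true if $\QEC$ is replaced by the atomic condition together with the Legendre--Hadamard condition? Is the lower density bound needed in codimension one, where the construction of this section is not possible?
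\end{question}

\end{document}
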